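# The paramagnetic inequality for the Pauli heat kernel

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that an external gauge field can only increase the heat trace of the Pauli operator. This is the paramagnetic conjecture of Hogreve, Schrader and Seiler without a scalar potential; with a potential the conjecture is known to be false. The inequality is sharp. It holds in every dimension and at every temperature, for abelian and non-abelian fields that are periodic or have compactly supported curvature. In the plane the exponential can be replaced by any nonnegative convex function. We also give a version on spin manifolds, and a monotonicity theorem in Planck's constant that allows position-dependent masses.

## 1 Introduction

A magnetic field acts on an electron in two opposite ways. Its effect on the orbital motion is diamagnetic: for a spinless particle, the heat kernel in any field is dominated by the heat kernel without the field [15]. Its coupling to the spin lowers the energy. The competition between the two effects governs both the magnetism of the electron gas and the size of fermion determinants in gauge theory.

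In 1978 Hogreve, Schrader and Seiler [12] conjectured that the spin always wins, so that the diamagnetic inequality is reversed for the Pauli operator. Avron and Simon [4] soon showed that this fails when an arbitrary scalar potential is allowed. Their Aharonov–Bohm example needs the potential. It leaves untouched the case that arises in gauge theory, where the Pauli operator is the square of the Dirac operator. To the best of our knowledge this case has remained open, even for abelian fields in the plane.

We settle it here. The inequality (i) holds in all dimensions and for all unitary gauge groups, (ii) needs no smallness, symmetry or sign condition on the field, (iii) is strict for periodic fields with nonzero curvature, and (iv) extends in the plane to Fermi statistics at any density.

Section 2 fixes notation and reviews earlier results. Section 3 proves the inequality for periodic fields. Section 4 treats localized fields, determinants and the planar electron gas. Section 5 gives two extensions, and Section 6 lists what remains open.

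## 2 Pauli operators and earlier inequalities

Let $\gamma_1,\dots,\gamma_d$ be Hermitian $N\times N$ matrices with $\gamma_j\gamma_l+\gamma_l\gamma_j=2\delta_{jl}$. A gauge field is a family $A=(A_1,\dots,A_d)$ of smooth Hermitian $r\times r$ matrix functions on $\mathbb R^d$. Put $\pi_j=-i\partial_j-A_j$, with curvature $F_{jl}=-i[\pi_j,\pi_l]$. The Dirac and Pauli operators are

$$
D=\sum_j\gamma_j\pi_j,\qquad H_A=D^2=\sum_j\pi_j^2+W,\qquad W=i\sum_{j<l}\gamma_j\gamma_lF_{jl}.
$$

We study the normalized diagonal of the heat kernel,

$$
p_t^A(x)=\frac1{Nr}\operatorname{tr}e^{-tH_A}(x,x),\qquad p_t^0=(4\pi t)^{-d/2}.
$$

It does not depend on the choice of the $\gamma_j$. Indeed, its expansion in $W$ involves only normalized traces of even products of the $\gamma_j$, and the anticommutation relations fix these.

We call $A$ *periodic* if it is the lift of a unitary connection on a Hermitian vector bundle over a flat torus $T=\mathbb R^d/\mathcal L$. The bundle may be nontrivial. On $T$ consider

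$$
D(k)=D+\sum_jk_j\gamma_j,\qquad k\in\mathbb R^d .
$$

If $e^{iG\cdot x}$ is $\mathcal L$-periodic, then $D(k+G)=e^{-iG\cdot x}D(k)e^{iG\cdot x}$. Traces are therefore functions on the dual torus $T^*$, which we equip with its uniform probability measure $dk$. Bloch decomposition gives

$$
Nr\int_Tp_t^A(x)\,dx=\int_{T^*}\operatorname{Tr}e^{-tD(k)^2}\,dk. \tag{1}
$$

We use two more standard facts. The first is Weyl's law [5, Ch. 2]:

$$
\lim_{t\to0}t^{d/2}\operatorname{Tr}e^{-tD(k)^2}=Nr|T|(4\pi)^{-d/2}. \tag{2}
$$

This convergence is dominated for bounded $k$, because $D(k)^2\ge\frac12D^2-|k|^2$. The second is Hölder's inequality for Schatten norms [16]. If $\rho\ge0$ is trace class, the $B_i$ are bounded, $s_i\ge0$ and $\sum s_i=1$, then

$$
\bigl|\operatorname{Tr}(B_0\rho^{s_0}B_1\rho^{s_1}\cdots B_n\rho^{s_n})\bigr|\le\|B_0\|\cdots\|B_n\|\operatorname{Tr}\rho. \tag{3}
$$

Earlier positive results are of three kinds.

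- Lieb (see [2]) showed that a homogeneous field lowers the ground state energy. Avron and Seiler [3] treated certain polynomial fields.
- Brydges, Fröhlich and Seiler [6] used reflection positivity to show that the lattice fermion determinant is largest at zero field. In the continuum such a bound concerns an integral of the heat trace over $t$, not the heat trace itself.
- Vafa and Witten [18] (see also [1]) used index theory to bound Dirac eigenvalues from above, uniformly in the field, with constants that are not sharp.

Our proof shares with [18] the idea that topology forces low-lying spectrum. Its tools are Quillen's Chern character form [14], taken over the family of flat twists as in Lusztig's work [13], and the Hölder estimate that Getzler and Szenes [8] applied to the cocycle of [11]. The point is that for this family the Hölder estimate is an equality when the field vanishes.

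## 3 Our result: the paramagnetic inequality

**Theorem 1.** *Let $A$ be a periodic gauge field. For every $t>0$,*

$$
\frac1{|T|}\int_Tp_t^A(x)\,dx\ \ge\ (4\pi t)^{-d/2}.
$$

*Equality holds if and only if $F\equiv0$.*

*Proof.* If $d$ is odd, add a variable on which $A$ does not depend and set $A_{d+1}=0$. Both sides are multiplied by $(4\pi t)^{-1/2}$, so we may assume that $d$ is even. The matrix $\Gamma=\gamma_d\cdots\gamma_1$ is then unitary, anticommutes with every $\gamma_j$, and satisfies $\Gamma\gamma_1\cdots\gamma_d=1$.

Write $H=tD(k)^2$ and $\rho=e^{-H}$. For differential operators $B_1,\dots,B_n$ define

$$
\langle B_1,\dots,B_n\rangle=\int_{\Delta_n}\operatorname{Tr}\bigl(\Gamma\rho^{s_0}B_1\rho^{s_1}\cdots B_n\rho^{s_n}\bigr)\,ds .
$$

Here $\Delta_n=\{s_i\ge0,\ \sum s_i=1\}$ has volume $1/n!$. The operators $\rho^s$, $0\le s\le1$, are uniformly bounded and strongly continuous on each Sobolev space, and at least one $s_i$ is at least $1/(n+1)$. Hence the product inside the trace is smoothing, and the trace is continuous on $\Delta_n$. The same observation justifies Duhamel's formula and the cyclic permutations below. Set

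$$
\Omega_t(k)=\sum_{\sigma\in S_d}\operatorname{sgn}(\sigma)\,\langle\gamma_{\sigma(1)},\dots,\gamma_{\sigma(d)}\rangle .
$$

We establish three claims:

1. $t^{d/2}\int_{T^*}\Omega_t\,dk$ does not depend on $t$.
2. Its limit as $t\to0$ is $Nr|T|(4\pi)^{-d/2}$.
3. $|\Omega_t(k)|\le\operatorname{Tr}\rho$, with equality only if $F\equiv0$.

The first two give the exact identity

$$
\int_{T^*}\Omega_t(k)\,dk=Nr|T|\,(4\pi t)^{-d/2}. \tag{4}
$$

The theorem follows from (1), (4) and the third claim. If $F\equiv0$, then $A$ is gauge equivalent to $0$ on $\mathbb R^d$ and equality holds.

*Proof of Claim 1.* Use the coordinates $y_0=\sqrt t$ and $y_j=k_j$. Put $\mathcal D=y_0D(k)$ and $\mathcal D_a=\partial\mathcal D/\partial y_a$. Then $H=\mathcal D^2$ and $\partial H/\partial y_a=\{\mathcal D,\mathcal D_a\}$, the anticommutator. Consider the $d$-form

$$
\omega=\sum_{a_1,\dots,a_d=0}^d\langle\mathcal D_{a_1},\dots,\mathcal D_{a_d}\rangle\,dy_{a_1}\wedge\dots\wedge dy_{a_d}.
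$$

Conjugation by $e^{iG\cdot x}$ shows that $\omega$ is a form on $(0,\infty)\times T^*$. Its restriction to a slice $y_0=\sqrt t$ is $t^{d/2}\Omega_t\,dk_1\wedge\dots\wedge dk_d$. By Stokes' theorem it suffices to prove that $d\omega=0$.

The second derivatives of $\mathcal D$ are symmetric in their indices and do not contribute to $d\omega$. By Duhamel's formula, differentiating the factor $\rho^{s_i}$ in $y_b$ inserts the entry $-\{\mathcal D,\mathcal D_b\}$ after the first $i$ entries of the bracket. Moving $dy_b$ to that position and relabelling, we get

$$
d\omega=-\sum_{a_0,\dots,a_d}\ \sum_{i=0}^d(-1)^i\bigl\langle\mathcal D_{a_0},\dots,\{\mathcal D,\mathcal D_{a_i}\},\dots,\mathcal D_{a_d}\bigr\rangle\,dy_{a_0}\wedge\dots\wedge dy_{a_d}.
$$

Since $\mathcal D$ commutes with $\rho$, the sum over $i$ telescopes to

$$
\operatorname{Tr}(\Gamma\mathcal DY)+(-1)^d\operatorname{Tr}(\Gamma Y\mathcal D),\qquad Y=\int_{\Delta_{d+1}}\rho^{s_0}\mathcal D_{a_0}\rho^{s_1}\cdots\mathcal D_{a_d}\rho^{s_{d+1}}\,ds .
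$$

This vanishes, because $d$ is even and $\mathcal D\Gamma=-\Gamma\mathcal D$.

*Proof of Claim 2.* We have $D(k)^2=\sum_j(\pi_j+k_j)^2+W$. Thus $[\gamma_j,H]=t[\gamma_j,W]$ is bounded, with norm $O(t)$, and

$$
[\gamma_j,\rho^s]=-t\int_0^s\rho^{v}[\gamma_j,W]\rho^{s-v}\,dv .
$$

In each bracket of $\Omega_t$, move all the $\gamma_j$ to the left of all the powers of $\rho$. By (3), each of the finitely many commutations produces an error of at most $Ct\operatorname{Tr}\rho$. Since $\Gamma\gamma_{\sigma(1)}\cdots\gamma_{\sigma(d)}=\operatorname{sgn}(\sigma)$, we obtain

$$
|\Omega_t(k)-\operatorname{Tr}\rho|\le Ct\operatorname{Tr}\rho ,
$$

with $C$ independent of $k$ and $t$. Now apply (2).

*Proof of Claim 3.* The matrices $\Gamma$ and $\gamma_j$ are unitary. By (3), each of the $d!$ brackets in $\Omega_t$ has modulus at most $\operatorname{Tr}\rho/d!$.

Suppose that $|\Omega_t(k)|=\operatorname{Tr}\rho$. By continuity, every integrand then has modulus $\operatorname{Tr}\rho$ on all of $\Delta_d$. Take $\sigma(1)=j$ and $s_0=s_1=\frac12$. Since $\gamma_{\sigma(2)}\cdots\gamma_{\sigma(d)}\Gamma=\pm\gamma_j$, we find

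$$
\operatorname{Tr}\bigl(\rho^{1/2}\gamma_j\rho^{1/2}\gamma_j\bigr)=\operatorname{Tr}\rho ,
$$

the left side being nonnegative. This says that $\rho^{1/2}-\gamma_j\rho^{1/2}\gamma_j$ has Hilbert–Schmidt norm zero. So $\gamma_j$ commutes with $H$, and

$$
0=[W,\gamma_j]=2i\sum_l\gamma_lF_{lj}.
$$

Taking the anticommutator with $\gamma_l$ gives $F_{lj}=0$. ∎

The average over $k$ in (1) cannot be dropped. For $A=0$ and $k\ne0$ in $T^*$, the trace $\operatorname{Tr}e^{-tD(k)^2}$ decays exponentially in $t$.

## 4 Consequences

### 4.1 Localized fields and fermion determinants

The next theorem concerns a single localized field in $\mathbb R^d$. Only the curvature needs to have compact support, so planar fields of arbitrary total flux are included.

**Theorem 2.** *Suppose that $F$ has compact support. For every $t>0$ the function $p_t^A-p_t^0$ is integrable, and*

$$
\Delta_A(t):=Nr\int_{\mathbb R^d}\bigl(p_t^A(x)-p_t^0\bigr)\,dx\ \ge\ 0 .
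$$

*Proof.* Fix $t$. The covariant Feynman–Kac formula [9] writes $p_t^A(x)/p_t^0$ as an expectation over Brownian loops based at $x$. The integrand is bounded by $e^{t\|W\|_\infty}$. It depends only on the gauge class of $A$ on an open set containing the loop. Consequently, if $A$ and $A'$ are gauge equivalent on the ball of radius $R$ about $x$, then

$$
|p_t^A(x)-p_t^{A'}(x)|\le Ce^{-cR^2}, \tag{5}
$$

where $C$ and $c$ depend only on $d$, $t$ and a bound for the two curvatures. A flat field on a ball is gauge equivalent to $0$, so (5) gives the integrability.

Let $L$ be so large that $F$ is supported in $[-L/4,L/4]^d$. Choose a smooth odd function $\varphi$ on $\mathbb R$ such that

$$
\varphi(s)=s\ \text{ for }|s|\le L,\qquad\varphi(s)\ge L\ \text{ for }L\le s\le3L,\qquad\varphi(4L-s)=\varphi(s).
$$

It has period $8L$. Let $A^L$ be the pullback of $A$ under $\Phi(x)=(\varphi(x_1),\dots,\varphi(x_d))$. This is a periodic gauge field.

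On each cube $4Ln+[-L,L]^d$, $n\in\mathbb Z^d$, the map $\Phi$ is an isometry onto $[-L,L]^d$. The curvature of $A^L$ vanishes outside the cubes $4Ln+[-L/4,L/4]^d$, and it is bounded independently of $L$. A reflection only changes the signs of some $\gamma_j$, so it does not affect $p_t$.

By (5), we have $p_t^{A^L}(x)=p_t^A(\Phi(x))+O(e^{-c'L^2})$ on the cubes $4Ln+[-L/2,L/2]^d$, and $p_t^{A^L}=p_t^0+O(e^{-c'L^2})$ elsewhere. A period cell contains $2^d$ of these cubes. Theorem 1 therefore gives

$$
0\le2^d\int_{[-L/2,L/2]^d}\bigl(p_t^A-p_t^0\bigr)\,dx+O\bigl(L^de^{-c'L^2}\bigr).
$$

Let $L\to\infty$. ∎

In Schwinger's proper-time representation, the fermion determinant relative to the free one is

$$
\log\det\nolimits_w(A)=-\frac12\int_0^\infty w(t)\,\Delta_A(t)\,\frac{dt}t .
$$

Theorem 2 gives $\det_w(A)\le1$ for every weight $w\ge0$. This covers the mass weight $e^{-m^2t}$ in dimensions two and three. In dimension four it covers proper-time cutoffs and the Pauli–Villars weight $e^{-m^2t}(1-e^{-M^2t})^2$, before charge renormalization.

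### 4.2 The planar electron gas

Let $d=2$, and let $\gamma_1,\gamma_2$ be the first two Pauli matrices. Then $H_A=H_+\oplus H_-$ splits according to the spin. For a periodic field, let $n_\pm$ be the density of states measures of $H_\pm$ per unit area, and put $n=n_++n_-$. Without a field, $dn=\frac r{2\pi}\,dE$ on $[0,\infty)$.

**Theorem 3.** *Let $A$ be a periodic gauge field in the plane.*

*(i) There is a measure $\nu$ on $[0,\infty)^2$, with marginals $n_+$ and $n_-$, such that the image of $\nu\otimes ds$, $0\le s\le1$, under $(E,E',s)\mapsto(1-s)E+sE'$ is $\frac r{4\pi}$ times Lebesgue measure on $[0,\infty)$.*

*(ii) For every convex $\phi:[0,\infty)\to[0,\infty)$,*

$$
\int\phi\,dn\ \ge\ \frac r{2\pi}\int_0^\infty\phi(E)\,dE .
$$

*Proof.* (i) Conjugation by either $\gamma_j$ exchanges the two diagonal blocks of $\rho$. Call the result $\tilde\rho$. Both $\rho$ and $\tilde\rho$ commute with $\Gamma$. Hence

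$$
\Omega_t(k)=2\int_0^1(1-s)\operatorname{Tr}\bigl(\rho^{1-s}\tilde\rho^{\,s}\bigr)\,ds=2\int_0^1\operatorname{Tr}\bigl(e^{-(1-s)tH_+(k)}e^{-stH_-(k)}\bigr)\,ds .
$$

Let $\psi_a^\pm$ be orthonormal eigenbases of $H_\pm(k)$, with eigenvalues $E_a^\pm$, and define

$$
\nu=\frac1{|T|}\int_{T^*}\sum_{a,b}\bigl|(\psi_a^+,\psi_b^-)\bigr|^2\,\delta_{(E_a^+,E_b^-)}\,dk .
$$

Its marginals are $n_\pm$ by Parseval's identity. Identity (4) now reads

$$
\int\!\!\int_0^1e^{-t[(1-s)E+sE']}\,ds\,d\nu(E,E')=\frac r{4\pi t}\qquad\text{for all }t>0 .
$$

Uniqueness of the Laplace transform proves (i).

(ii) Integrate $\phi((1-s)E+sE')\le(1-s)\phi(E)+s\phi(E')$ against $\nu\otimes ds$. ∎

Taking $\phi(E)=\log(1+e^{-\beta(E-\mu)})$ shows that a periodic field never lowers the pressure of the planar Fermi gas, whatever the temperature and the chemical potential. Taking $\phi=(E_0-\cdot\,)_+$ and a Legendre transform shows that the ground state energy per unit area at density $\varrho$ is at most its free value $\pi\varrho^2/r$. The same choice gives

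$$
n([0,E_0])\ \ge\ \frac1{E_0}\int(E_0-E)_+\,dn(E)\ \ge\ \frac{rE_0}{4\pi},
$$

which is half the free value. The factor one half is optimal. For $r=1$ and a constant field $B>0$, one has $n([0,E_0])=B/2\pi$ whenever $0\le E_0<2B$.

## 5 Two extensions

### 5.1 Curved spaces

Let $X$ be a closed connected Riemannian spin manifold of even dimension $d$, and put $N=2^{d/2}$. Let $D$ be the Dirac operator twisted by a Hermitian bundle of rank $r$ with unitary connection. Given a smooth map $\psi:X\to T$, let $c_j$ be Hermitian Clifford multiplication by $\psi^*dx_j$, and set $D(k)=D+\sum_jk_jc_j$.

**Theorem 4.** *If $|\psi^*dx_j|\le1$ for all $j$, then for every $t>0$*

$$
\int_{T^*}\operatorname{Tr}e^{-tD(k)^2}\,dk\ \ge\ |\deg\psi|\;Nr|T|\,(4\pi t)^{-d/2}.
$$

*Proof.* Define $\Gamma$ in oriented orthonormal frames, and define $\Omega_t$ with $c_j$ in place of $\gamma_j$. The proof of Claim 1 is unchanged. The bound $|\Omega_t|\le\operatorname{Tr}\rho$ holds because $\|c_j\|\le1$.

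In Claim 2, the commutator $[c_j,H]$ is now $t$ times a first-order operator. For $t\le1$ it therefore equals $\sqrt t\,B(1+H)^{1/2}$ with $B$ uniformly bounded. We have the Schatten norm estimate

$$
\|(1+H)^{1/2}\rho^s\|_{1/s}\le Cs^{-1/2}\bigl(\operatorname{Tr}e^{-H/2}\bigr)^s,
$$

and $s^{-1/2}$ is integrable. So each commutation produces an error $O(\sqrt t\operatorname{Tr}e^{-H/2})=O(t^{(1-d)/2})$.

The antisymmetrized product $\frac1{d!}\sum_\sigma\operatorname{sgn}(\sigma)\,\Gamma c_{\sigma(1)}\cdots c_{\sigma(d)}$ is multiplication by the Jacobian $J$ of $\psi$. The local Weyl law [5, Ch. 2] gives

$$
t^{d/2}\operatorname{Tr}(J\rho)\to Nr(4\pi)^{-d/2}\int_XJ=Nr(4\pi)^{-d/2}|T|\deg\psi .\qquad∎
$$

### 5.2 Position-dependent masses

We return to the flat torus and add a mass term. This is a smooth Hermitian endomorphism $M(x)$ that anticommutes with every $\gamma_j$. For $h>0$ put

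$$
D_h(k)=hD(k)+M,\qquad I_f(h)=\frac{h^d}{|T|}\int_{T^*}\operatorname{Tr}f(D_h(k))\,dk .
$$

For $f\in C_c^\infty(\mathbb R)$, the semiclassical Weyl law [7] identifies $I_f(0+)$ with the phase-space integral

$$
\frac1{(2\pi)^d|T|}\int_T\int_{\mathbb R^d}\operatorname{tr}f\bigl(\gamma\cdot\xi+M(x)\bigr)\,d\xi\,dx .
$$

The next theorem is a Dirac analogue of Stubbe's monotonicity theorem for Schrödinger operators [17]. The combination of a sum rule with the trapezoidal rule is borrowed from Harrell and Stubbe [10].

**Theorem 5.** *Let $d\le2$. Let $f$ be smooth and even, with $f''$ nonincreasing on $[0,\infty)$ and $|f^{(n)}(\lambda)|\le C_n(1+|\lambda|)^{1-n}$ for all $n$. Put $f_\Lambda(\lambda)=f(\lambda)\chi(\lambda/\Lambda)$, where $\chi\in C_c^\infty$ is even and equals $1$ near $0$. Then*

$$
\mathcal E(h)=\lim_{\Lambda\to\infty}\bigl[I_{f_\Lambda}(0+)-I_{f_\Lambda}(h)\bigr]
$$

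*exists, does not depend on $\chi$, and is a nonnegative nondecreasing function of $h$.*

*Proof.* Let $P_j=h(\pi_j+k_j)$, so that $\{D_h,\gamma_j\}=2P_j$. In an eigenbasis of $D_h(k)$ this reads $(P_j)_{ab}=\frac12(\lambda_a+\lambda_b)(\gamma_j)_{ab}$. Define

$$
\mu_h=\frac1{|T|}\int_{T^*}\sum_{j,a,b}|(\gamma_j)_{ab}|^2\,\delta_{(\lambda_a,\lambda_b)}\,dk .
$$

Let $g\in C_c^\infty$. We have $h\partial_h\operatorname{Tr}g(D_h)=\sum_j\operatorname{Tr}(g'(D_h)\gamma_jP_j)$. Also, the $k_j$-derivative of the periodic function $\operatorname{Tr}(P_j\,g(D_h))$ has mean zero. By first-order perturbation theory, this second fact says that

$$
\int_{T^*}\Bigl[\operatorname{Tr}g(D_h)+\sum_{a,b}\frac{\lambda_a+\lambda_b}2\,\frac{g(\lambda_a)-g(\lambda_b)}{\lambda_a-\lambda_b}\,|(\gamma_j)_{ab}|^2\Bigr]dk=0 .
$$

The sums converge absolutely because $\gamma_j$ preserves all Sobolev spaces. Summing over $j$ and combining the two facts gives

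$$
I_g'(h)=h^{d-1}\!\int K_g\,d\mu_h,\qquad K_g(x,y)=\frac{x+y}2\Bigl[\frac{g'(x)+g'(y)}2-\frac{g(x)-g(y)}{x-y}\Bigr].
$$

We next remove the cutoff. If $g(\lambda)=\phi(\lambda^2)$ and $z_s=sx^2+(1-s)y^2$, then

$$
K_g(x,y)=\frac{(x^2-y^2)^2}4\int_0^1\bigl[\phi''(z_s)+s(1-s)(x+y)^2\phi'''(z_s)\bigr]\,ds .
$$

Since $s(1-s)(x+y)^2\le z_s$, it follows that, uniformly in $\Lambda\ge1$,

$$
|K_{f_\Lambda}(x,y)|\le C(x^2-y^2)^2\bigl[(1+x^2)^{-3/2}+(1+y^2)^{-3/2}\bigr].
$$

Fix $h_0$ and let $h\le h_0$. The operator $[D_h^2,\gamma_j]=2[D_h,P_j]$ has norm at most $Ch$, so

$$
\sum_b(\lambda_a^2-\lambda_b^2)^2|(\gamma_j)_{ab}|^2\le Ch^2 .
$$

Since $d\le2$, Weyl's bound gives $\operatorname{Tr}(1+D_h^2)^{-3/2}\le Ch^{-d}$. Hence $|I'_{f_\Lambda}(h)|\le Ch$, and dominated convergence yields

$$
\mathcal E(h)=-\int_0^hv^{d-1}\int K_f\,d\mu_v\,dv .
$$

It remains to check that $K_f\le0$. For $x>y$, the bracket in $K_f$ equals

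$$
\frac1{2(x-y)}\int_{\mathbb R}w(z)f'''(z)\,dz,\qquad w(z)=\bigl((x-z)(z-y)\bigr)_+ .
$$

For $z\ge0$ we have $f'''(z)\le0$ and $(x+y)(w(z)-w(-z))\ge0$. Since $f'''$ is odd, $K_f\le0$ follows. ∎

For example, $f(\lambda)=\sqrt{\lambda^2+m^2}$ with $m>0$ is admissible. The energy of the corresponding Dirac sea is thus never below its local density approximation.

## 6 Discussion

We have shown that, without a scalar potential, the spin always dominates the orbital motion in the heat trace. The proof compares the heat trace with the quantity $\Omega_t$, whose average over the dual torus is the same for all gauge fields.

Two questions remain. We do not know whether Theorem 3(ii) holds for $d\ge3$. There the positive measure $\nu$ is replaced by a complex multilinear expression, and our argument reaches only mixtures of exponentials. We also have not proved strict inequality in Theorem 2 for nonzero curvature, because strictness is lost in the limit $L\to\infty$.
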